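\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb, amsthm, geometry}
\usepackage{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\tmix}{t_{\mathrm{mix}}}

\title{Sampling Independent Sets in Sparse Random Graphs\\ up to the Algorithmic Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Sampling from the hard-core model, a distribution on the independent sets of a graph, is a standard test of Markov chain methods. On random graphs of average degree $d$, rapid mixing has been known only for fugacities $\lambda$ of order $1/d$ in the Erd\H{o}s--R\'enyi model and of order $d^{-1/2}$ in the regular model. Spectral arguments meet two obstacles: eigenvalues localized at vertices of high degree, and the imbalanced subgraphs that the chain visits. We remove both with a weighted non-backtracking pencil, which we analyze after centering. In both models and for large $d$, we prove that the Glauber dynamics has relaxation time $O(n)$ for every $\lambda\le c/\log d$. It therefore samples independent sets of density $(1-o_d(1))(\log d)/d$, asymptotically the largest that any efficient algorithm is known to find. We also prove that the mixing time is exponential once $\lambda\ge1+\varepsilon$. The mixing threshold is thus located within a factor $O(\log d)$.
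\end{abstract}

\section{Introduction}
Random independent sets model lattice gases, loss networks and wireless scheduling. The hard-core model with fugacity $\lambda>0$ gives an independent set $S$ probability proportional to $\lambda^{|S|}$. Its usual sampler is the Glauber dynamics, which updates one vertex at a time. On worst-case graphs of maximum degree $d$, efficient sampling is possible below the tree uniqueness threshold $\lambda_c\sim e/d$ \citep{weitz} and impossible above it unless $\mathrm{NP}=\mathrm{RP}$ \citep{sly}.

For a random graph, the location of the threshold is a long-standing question. A natural limit is the density $(\log d)/d$, which corresponds to $\lambda=d^{o(1)}$. No polynomial-time algorithm is known to find even one independent set that is denser by a constant factor. Local algorithms provably fail there \citep{gs,rv}, and \citet{coe} showed that local Markov chains become exponentially slow.

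Positive results are of two types. The first rests on the decay of correlations. For $G(n,d/n)$ it gives approximate counting \citep{sssy} and rapid mixing \citep{bggs,ef} up to $\lambda\approx e/d$, and it stops at uniqueness. The second type is spectral. \citet{cccyz} proved rapid mixing whenever $\lambda$ is below roughly the reciprocal of the magnitude of the smallest adjacency eigenvalue. For random $d$-regular graphs this reaches $\lambda\approx1/(2\sqrt d)$, or density about $(\log d)/(2d)$. \citet{gjmpps} gave a short proof through a Bochner identity. These are the largest ranges known to us.

Two obstacles stand in the way of the spectral method. A vertex with $k$ neighbors creates a localized eigenvalue near $-\sqrt k$, which makes the criterion void on $G(n,d/n)$ and caps it at $d^{-1/2}$ on regular graphs. In addition, the relevant matrix is a submatrix selected by the state of the chain. Its degrees can be very uneven, and it has a large mean component.

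A similar pair of obstacles arises in estimating the number of communities in a network. There, \citet{shaole} combine two devices in one operator. They center the adjacency matrix, which deals with imbalance, and they add the diagonal term of the non-backtracking spectrum, which offsets the eigenvalues caused by high degrees. We carry this combination over to Markov chains, although we use neither their exact operator nor their theorems. The main observation is that the sum of squares usually discarded from the Bochner identity pays for a diagonal term of non-backtracking type.

We prove rapid mixing for all $\lambda\le c/\log d$, on both Erd\H{o}s--R\'enyi and random regular graphs (Theorem~\ref{thm:fast}), and exponentially slow mixing for all $\lambda\ge1+\varepsilon$ (Theorem~\ref{thm:slow}). The threshold is therefore $d^{o(1)}$, and the dynamics samples all the way to density $(1-o_d(1))(\log d)/d$. The range between $c/\log d$ and $1$ is left open.

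Section~\ref{sec:prelim} sets up notation and describes the two obstacles. Section~\ref{sec:operator} introduces the operator, derives a mixing criterion from it, and verifies the criterion for random graphs. Section~\ref{sec:threshold} states the main theorems, and Section~\ref{sec:practice} gives algorithmic consequences. Section~\ref{sec:discussion} contains further remarks. The longer proofs are in the appendices.

\section{Preliminaries}\label{sec:prelim}
Let $G=(V,E)$ be a simple graph with $n$ vertices and adjacency matrix $A$. We write $N(u)$ for the neighborhood of $u$, and $N[u]=N(u)\cup\{u\}$. The hard-core measure is $\mu(S)=\lambda^{|S|}/Z$ on independent sets $S$, and $\E$ denotes expectation under $\mu$. One step of the Glauber dynamics picks a uniform vertex $u$ and removes it from $S$. If no neighbor of $u$ is in $S$, it then inserts $u$ with probability $\lambda/(1+\lambda)$.

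A vertex $u$ is \emph{available} in $S$ if $S\cap N[u]=\emptyset$, and $\xi_u$ is the indicator of this event. For a real function $f$ on independent sets, put $\phi_u(S)=f(S\cup u)-f(S)$ if $u$ is available, and $\phi_u(S)=0$ otherwise. The transition matrix is $I+L/\{(1+\lambda)n\}$, where
\[
Lf(S)=\lambda\sum_{u}\phi_u(S)-\sum_{u\in S}\phi_u(S\setminus u).
\]
The \emph{gap} $\gamma$ is the smallest positive eigenvalue of $-L$. The transition matrix is an average of projections, so the relaxation time is $(1+\lambda)n/\gamma$. The worst-case mixing time satisfies \citep[Chapter 12]{lp}
\begin{equation}\label{eq:tmix}
\tmix\le\frac{(1+\lambda)n}{\gamma}\log\frac{4}{\min_S\mu(S)}+1 .
\end{equation}

A \emph{random graph of degree $d$} means either $G(n,d/n)$ or the uniform $d$-regular graph. We set $p=d/n$ and $\ell=\log d$. The degree $d$ is fixed and larger than an absolute constant, and ``with high probability'' refers to $n\to\infty$. The constants $c,C,C_1$ are absolute.

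\subsection{The adjacency criterion fails at high-degree vertices}
Given $f$, define
\[
\cN=\sum_u\E\phi_u^2,\qquad
\cD_u=\lambda\sum_{w\notin N[u]}\E\big[\xi_u\xi_w\{\phi_u(S\cup w)-\phi_u(S)\}^2\big],\qquad \cD=\sum_u\cD_u .
\]
By reversibility, $-\E[fLf]=\lambda\cN$. The following identity goes back to \citet{bcdp} and \citet{kko}. We include its proof in Appendix~\ref{app:bochner}.

\begin{lemma}[Bochner identity]\label{lem:bochner}
$\lambda^{-1}\E(Lf)^2=(1+\lambda)\cN+\lambda\,\E[\phi^\top A\phi]+\cD$.
\end{lemma}

Applying the lemma to an eigenfunction shows that $\gamma\ge1/2$ as soon as
\begin{equation}\label{eq:goal}
-\lambda\,\E[\phi^\top A\phi]\le\tfrac12\cN+\cD\qquad\text{for every }f .
\end{equation}
The known criterion drops $\cD$ and bounds the left side by the smallest eigenvalue of $A$. An induced star with $k$ leaves forces that eigenvalue to be at most $-\sqrt k$, and $G(n,d/n)$ contains such stars with $k\to\infty$. Yet the dynamics is fast on every tree for constant $\lambda$ \citep{ehsv}. These localized eigenvalues should therefore be harmless.

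\subsection{Uncentered bounds fail on the available subgraph}
This subsection is only motivation. The vector $\phi$ is supported on the available vertices. When $\lambda=d^{-o(1)}$, a typical vertex has about $\ell/\lambda$ available neighbors. Bounding $\lambda\phi^\top A\phi$ by absolute values then costs a factor $\ell$ where \eqref{eq:goal} allows $1/2$. The large part of $A$ is its mean $p\mathbf 1\mathbf 1^\top$, which is positive semidefinite and can be removed by centering. However, $f$ may concentrate on rare states. The centered bound must therefore hold for all subgraphs at once, including very imbalanced ones.

\section{Weighted non-backtracking operator with centering}\label{sec:operator}
For vertex weights $q\in[0,1]^V$, let $A_q$ have entries $\sqrt{q_uq_v}A_{uv}$. Let $D_q$ be the diagonal matrix of the row sums of their squares, so that $(D_q)_{uu}=q_u(Aq)_u$. Define
\[
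H_q(r)=rI+A_q+\tfrac1{20}D_q .
\]
We call $G$ \emph{$r$-positive} if $H_q(r)\succeq0$ for every $q\in[0,1]^V$. Equivalently,
\begin{equation}\label{eq:pencil}
-h^\top Ah\le r\sum_u\frac{h_u^2}{q_u}+\frac1{20}\sum_uh_u^2(Aq)_u
\end{equation}
for all $q\in[0,1]^V$ and all $h$ that vanish wherever $q$ does, with the convention $0/0=0$. Since $q$ may vanish, the property passes to induced subgraphs.

\subsection{Mixing criterion}
Call an edge \emph{short} if it lies on a cycle of length $3$ or $4$, and \emph{plain} otherwise. Write $A=A'+A''$ for the split into plain and short edges, and $N'(u)$, $N''(u)$ for the corresponding neighborhoods. For each state $S$, let
\begin{gather*}
Y_u=\#\{v\in N'(u):S\cap(N(v)\setminus u)=\emptyset\},\\
q_u=(1+\lambda)^{-Y_u}\,\mathbf 1\{S\cap N''(u)=\emptyset\},\qquad h_u=q_u\,\phi_u(S\setminus N[u]).
\end{gather*}
Up to a factor $1+\lambda$, the weight $q_u$ is the conditional probability that $u$ is available given the state outside its star. Such weights are familiar from local uniformity and occupancy arguments \citep{ehsvy,djpr}. \citet{chenliu} also combine a Bochner identity with an analysis on stars, for spin systems in a contraction regime.

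The next two propositions hold for every graph, every $\lambda>0$ and every $f$. The first replaces $\phi$ by its local average $h$.

\begin{proposition}[Averaging over stars]\label{prop:average}
\[
\lambda\,\big|\E[\phi^\top A'\phi]-\E[h^\top A'h]\big|\le\big(\tfrac18+\lambda^2\big)\cN+17\lambda\cD .
\]
\end{proposition}

The second controls both diagonal terms in \eqref{eq:pencil}, with no dependence on the degrees. The reason is that a vertex with many free neighbors has an exponentially small weight.

\begin{proposition}[Cancellation of high degrees]\label{prop:cancel}
\[
\E\sum_u\frac{h_u^2}{q_u}\le(1+\lambda)\cN,\qquad
\lambda\,\E\sum_uh_u^2(A'q)_u\le2(1+\lambda)\cN+3\lambda\cD .
\]
\end{proposition}

Both proofs are in Appendix~\ref{app:stars}. Together they give a deterministic criterion.

\begin{theorem}[Gap of an $r$-positive graph]\label{thm:criterion}
Suppose that $G$ is $r$-positive for some $r\ge5$, and that each vertex meets at most two short edges. If $\lambda\le1/(10r)$, then $\gamma\ge1/2$ on $G$ and on each of its nonempty induced subgraphs.
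\end{theorem}

\begin{proof}
Both hypotheses pass to induced subgraphs, so it suffices to treat $G$. We have $\|A''\|\le2$, $(A''q)_u\le2$ and $\|h\|^2\le\sum_uh_u^2/q_u$. Hence \eqref{eq:pencil} gives, in every state,
\[
-h^\top A'h\le(r+3)\sum_u\frac{h_u^2}{q_u}+\frac1{20}\sum_uh_u^2(A'q)_u .
\]
Also $-\E[\phi^\top A''\phi]\le2\cN$. By Propositions~\ref{prop:average} and~\ref{prop:cancel},
\[
-\lambda\E[\phi^\top A\phi]\le\Big\{2\lambda+\frac18+\lambda^2+\lambda(r+3)(1+\lambda)+\frac{1+\lambda}{10}\Big\}\cN+18\lambda\cD .
\]
Since $\lambda\le1/50$ and $\lambda(r+3)\le0.16$, the braces are less than $0.44$ and $18\lambda<1$. This proves \eqref{eq:goal}.
\end{proof}

\subsection{Centering gives positivity for all weights}
On a random graph, the order of $r$ is governed by the entropy of choosing one vertex of a sparse set, which is $\log d$.

\begin{proposition}[Uniform positivity]\label{prop:positive}
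With high probability, a random graph of degree $d$ is $(C\log d)$-positive, and each of its vertices meets at most two short edges.
\end{proposition}

The proof is in Appendix~\ref{app:positive}. For given $(q,h)$ we set aside $O(n\ell/d)$ exceptional vertices, whose edges are absorbed by the diagonal terms. On the remaining vertices we center $A$ and apply a self-normalized deviation bound, in which $D_q$ serves as the empirical variance.

\section{The Mixing Threshold on Random Graphs}\label{sec:threshold}
\subsection{Rapid mixing}
\begin{theorem}[Rapid mixing up to $c/\log d$]\label{thm:fast}
There are absolute constants $c,d_0>0$ with the following property. If $d\ge d_0$ and $G$ is a random graph of degree $d$, then with high probability
\[
\gamma\ge\tfrac12\qquad\text{and}\qquad \tmix=O\big(n^2\log(1/\lambda)\big),
\]
simultaneously for all $0<\lambda\le c/\log d$ and all nonempty induced subgraphs of $G$.
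\end{theorem}

\begin{proof}
Combine Theorem~\ref{thm:criterion} with Proposition~\ref{prop:positive}. Then use \eqref{eq:tmix} and $\min_S\mu(S)\ge\{\lambda/(1+\lambda)\}^n$.
\end{proof}

\subsection{Slow mixing}
In the other direction, a nearly maximum independent set traps the chain at constant fugacity.

\begin{theorem}[Slow mixing above $1$]\label{thm:slow}
For every $\varepsilon>0$ and $d\ge d_0(\varepsilon)$ there is $c(d,\varepsilon)>0$ such that, with high probability, a random graph of degree $d$ has $\tmix\ge e^{c(d,\varepsilon)n}$ for all $\lambda\ge1+\varepsilon$.
\end{theorem}

Worst-case mixing thus fails before the reconstruction threshold of the tree, which is $(\log d)^{2+o(1)}$ \citep{bst}. For the statement about all induced subgraphs, the range in Theorem~\ref{thm:fast} has the optimal order.

\begin{proposition}[Sharpness for induced subgraphs]\label{prop:sharp}
For large $d$ and each fixed $\lambda\in[C/\log d,1]$, with high probability $G(n,d/n)$ has an induced subgraph on which $\tmix\ge e^{\Omega(n)}$.
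\end{proposition}

Both results are proved in Appendix~\ref{app:slow}.

\section{Sampling and Counting}\label{sec:practice}
\begin{corollary}[Consequences]\label{cor}
In the setting of Theorem~\ref{thm:fast}, the following hold with high probability.
\begin{enumerate}
\item[(i)] At $\lambda=c/\log d$ we have $\E|S|\ge(n/d)\{\log d-2\log\log d-C\}$ and $\Var|S|\le2\E|S|$.
\item[(ii)] For $\lambda\le c/\log d$, the partition function $Z$ admits a fully polynomial randomized approximation scheme.
\item[(iii)] In the regular model, $\tmix=O_{d,\lambda}(n\log n)$ for each fixed $\lambda\le c/\log d$.
\end{enumerate}
\end{corollary}

The proof is in Appendix~\ref{app:cor}. By (i), the Glauber dynamics produces a nearly exact sample at a density that asymptotically matches the best known search algorithms.

\section{Discussions}\label{sec:discussion}
\subsection{Connection to non-backtracking walks}
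Consider edge weights $W_{uv}$ of modulus less than one. The weighted Ihara--Bass formula \citep{wf,bbk} says that $-1$ is an eigenvalue of the weighted non-backtracking matrix exactly when
\[
I+\Big(\frac{W_{uv}}{1-W_{uv}^2}\Big)_{u,v}+\mathrm{diag}\Big(\sum_v\frac{W_{uv}^2}{1-W_{uv}^2}\Big)
\]
is singular. This is the weighted form of the Bethe--Hessian \citep{skz}. For $W=A_q/r$, it equals $r^{-1}(rI+A_q+D_q/r)$ to leading order. The operator $H_q(r)$ enlarges the last term by a factor of order $\log d$. This enlargement is what allows positivity for all $q$ simultaneously.

\subsection{Future work directions}
First, we expect rapid mixing on the whole graph to persist up to a constant fugacity. By Proposition~\ref{prop:sharp}, a proof cannot treat all induced subgraphs alike. Second, Theorem~\ref{thm:slow} concerns the worst starting state. It does not rule out efficient sampling from the empty set for $\lambda>1$. Finally, we have not tried to improve the $O(n^2)$ mixing bound for $G(n,d/n)$.

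\begin{thebibliography}{99}\small
\bibitem[Alon and Friedland(2008)]{af} Alon, N. and Friedland, S. (2008). The maximum number of perfect matchings in graphs with a given degree sequence. \emph{Electron. J. Combin.} 15.
\bibitem[Benaych-Georges et al.(2020)]{bbk} Benaych-Georges, F., Bordenave, C. and Knowles, A. (2020). Spectral radii of sparse random matrices. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 56.
\bibitem[Bez\'akov\'a et al.(2022)]{bggs} Bez\'akov\'a, I., Galanis, A., Goldberg, L. A. and \v{S}tefankovi\v{c}, D. (2022). Fast sampling via spectral independence beyond bounded-degree graphs. \emph{ICALP}.
\bibitem[Bhatnagar et al.(2016)]{bst} Bhatnagar, N., Sly, A. and Tetali, P. (2016). Decay of correlations for the hardcore model on the $d$-regular random graph. \emph{Electron. J. Probab.} 21.
\bibitem[Boudou et al.(2006)]{bcdp} Boudou, A.-S., Caputo, P., Dai Pra, P. and Posta, G. (2006). Spectral gap estimates for interacting particle systems via a Bochner-type identity. \emph{J. Funct. Anal.} 232.
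\bibitem[Carlen et al.(2006)]{cll} Carlen, E., Lieb, E. H. and Loss, M. (2006). An inequality of Hadamard type for permanents. \emph{Methods Appl. Anal.} 13.
\bibitem[Chen et al.(2025)]{cccyz} Chen, X., Chen, Z., Chen, Z., Yin, Y. and Zhang, X. (2025). Rapid mixing on random regular graphs beyond uniqueness. \emph{FOCS}.
\bibitem[Chen and Liu(2026)]{chenliu} Chen, X. and Liu, K. (2026). A spectral local-to-global principle for spin systems on graphs with girth at least five. Preprint.
\bibitem[Chen et al.(2021)]{clv} Chen, Z., Liu, K. and Vigoda, E. (2021). Optimal mixing of Glauber dynamics: entropy factorization via high-dimensional expansion. \emph{STOC}.
\bibitem[Coja-Oghlan and Efthymiou(2015)]{coe} Coja-Oghlan, A. and Efthymiou, C. (2015). On independent sets in random graphs. \emph{Random Structures Algorithms} 47.
\bibitem[Davies et al.(2018)]{djpr} Davies, E., Jenssen, M., Perkins, W. and Roberts, B. (2018). On the average size of independent sets in triangle-free graphs. \emph{Proc. Amer. Math. Soc.} 146.
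\bibitem[Efthymiou and Feng(2023)]{ef} Efthymiou, C. and Feng, W. (2023). On the mixing time of Glauber dynamics for the hard-core and related models on $G(n,d/n)$. \emph{ICALP}.
\bibitem[Efthymiou et al.(2023)]{ehsv} Efthymiou, C., Hayes, T. P., \v{S}tefankovi\v{c}, D. and Vigoda, E. (2023). Optimal mixing via tensorization for random independent sets on arbitrary trees. \emph{RANDOM}.
\bibitem[Efthymiou et al.(2019)]{ehsvy} Efthymiou, C., Hayes, T. P., \v{S}tefankovi\v{c}, D., Vigoda, E. and Yin, Y. (2019). Convergence of MCMC and loopy BP in the tree uniqueness region for the hard-core model. \emph{SIAM J. Comput.} 48.
\bibitem[Friedman et al.(1989)]{fks} Friedman, J., Kahn, J. and Szemer\'edi, E. (1989). On the second eigenvalue in random regular graphs. \emph{STOC}.
\bibitem[Frieze and {\L}uczak(1992)]{fl} Frieze, A. and {\L}uczak, T. (1992). On the independence and chromatic numbers of random regular graphs. \emph{J. Combin. Theory Ser. B} 54.
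\bibitem[Gamarnik and Sudan(2017)]{gs} Gamarnik, D. and Sudan, M. (2017). Limits of local algorithms over sparse random graphs. \emph{Ann. Probab.} 45.
\bibitem[G\"obel et al.(2026)]{gjmpps} G\"obel, A., Jenssen, M., Michelen, M., Pappik, M., Perkins, W. and Schiller, L. (2026). A simple proof of rapid mixing on random regular graphs beyond uniqueness. Preprint.
\bibitem[Hayes(2006)]{hayes} Hayes, T. P. (2006). A simple condition implying rapid mixing of single-site dynamics on spin systems. \emph{FOCS}.
\bibitem[Jerrum et al.(1986)]{jvv} Jerrum, M., Valiant, L. and Vazirani, V. (1986). Random generation of combinatorial structures from a uniform distribution. \emph{Theoret. Comput. Sci.} 43.
\bibitem[Kondratiev et al.(2013)]{kko} Kondratiev, Y., Kuna, T. and Ohlerich, N. (2013). Spectral gap for Glauber type dynamics for a special class of potentials. \emph{Electron. J. Probab.} 18.
\bibitem[Levin and Peres(2017)]{lp} Levin, D. A. and Peres, Y. (2017). \emph{Markov Chains and Mixing Times}, 2nd ed. AMS.
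\bibitem[{\L}uczak(1991)]{luczak} {\L}uczak, T. (1991). The chromatic number of random graphs. \emph{Combinatorica} 11.
\bibitem[Rahman and Vir\'ag(2017)]{rv} Rahman, M. and Vir\'ag, B. (2017). Local algorithms for independent sets are half-optimal. \emph{Ann. Probab.} 45.
\bibitem[Saade et al.(2014)]{skz} Saade, A., Krzakala, F. and Zdeborov\'a, L. (2014). Spectral clustering of graphs with the Bethe Hessian. \emph{NeurIPS}.
\bibitem[Shao and Le(2024)]{shaole} Shao, Z. and Le, C. M. (2024). Determining the number of communities in sparse and imbalanced settings. arXiv:2406.04423.
\bibitem[Sinclair et al.(2017)]{sssy} Sinclair, A., Srivastava, P., \v{S}tefankovi\v{c}, D. and Yin, Y. (2017). Spatial mixing and the connective constant: optimal bounds. \emph{Probab. Theory Related Fields} 168.
\bibitem[Sly(2010)]{sly} Sly, A. (2010). Computational transition at the uniqueness threshold. \emph{FOCS}.
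\bibitem[Watanabe and Fukumizu(2009)]{wf} Watanabe, Y. and Fukumizu, K. (2009). Graph zeta function in the Bethe free energy and loopy belief propagation. \emph{NeurIPS}.
\bibitem[Weitz(2006)]{weitz} Weitz, D. (2006). Counting independent sets up to the tree threshold. \emph{STOC}.
\bibitem[Wormald(1999)]{wormald} Wormald, N. C. (1999). Models of random regular graphs. \emph{Surveys in Combinatorics}.
\end{thebibliography}

\appendix

\section{Proof of Lemma~\ref{lem:bochner}: Bochner identity}\label{app:bochner}
\begin{proof}
By reversibility, $\E(Lf)^2=-\lambda\sum_u\E[\phi_u(S)\{Lf(S\cup u)-Lf(S)\}]$. Let $u$ be available in $S$, and compare $Lf(S\cup u)$ with $Lf(S)$ term by term.
\begin{itemize}
\item Insertions at $w\in N[u]$ are possible only from $S$. They contribute $-\lambda\phi_w(S)$.
\item The removal of $u$ contributes $-\phi_u(S)$.
\item Insertions at an available $w\notin N[u]$ contribute $\lambda\{\phi_u(S\cup w)-\phi_u(S)\}$.
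\item Removals of $w\in S$ contribute $\phi_u(S\setminus w)-\phi_u(S)$.
\end{itemize}
Therefore
\[
Lf(S\cup u)-Lf(S)=L^{(u)}\phi_u(S)-(1+\lambda)\phi_u(S)-\lambda(A\phi)_u(S),
\]
where $L^{(u)}$ is the generator for the graph $G-N[u]$. Given $\xi_u=1$, the set $S$ has the hard-core law of $G-N[u]$. Hence $-\E[\xi_u\phi_uL^{(u)}\phi_u]=\cD_u$, and summing over $u$ gives the identity.
\end{proof}

\section{Proof of Propositions~\ref{prop:average} and~\ref{prop:cancel}: Averaging and cancellation}\label{app:stars}
We first record an inequality for product measures.

\begin{lemma}[Value at the empty set]\label{lem:cube}
Let $\pi$ be the law of a random subset of a $b$-element set that contains each element independently with probability $\lambda/(1+\lambda)$. Let $\beta=\pi(\emptyset)=(1+\lambda)^{-b}$. For a function $F$, put $\delta=F(\emptyset)-\pi(F)$ and
\[
\cE(F)=\lambda\sum_W\pi(W)\sum_{w\notin W}\{F(W\cup w)-F(W)\}^2 .
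\]
Then $\beta\delta^2\le\Var_\pi(F)\le\cE(F)$ and $\lambda(b+1)\beta\delta^2\le2\cE(F)$.
\end{lemma}

\begin{proof}
Expand $F=\sum_T\widehat F_T\chi_T$ in the orthonormal product basis. Then $\cE(F)=(1+\lambda)\sum_T|T|\widehat F_T^2\ge\Var_\pi(F)$, and $\beta\delta^2$ is one term of the sum that defines the variance. Next, $\chi_T(\emptyset)^2=\lambda^{|T|}$. By Cauchy--Schwarz and $1/j\le2/(j+1)$,
\[
\delta^2\le\frac{\cE(F)}{1+\lambda}\sum_{j\ge1}\binom bj\frac{\lambda^j}{j}\le\frac{\cE(F)}{1+\lambda}\cdot\frac{2(1+\lambda)^{b+1}}{\lambda(b+1)} .\qedhere
\]
\end{proof}

Let $k_u=\sum_{v\in N'(u)}\xi_v$. When $u$ is available we have $Y_u=k_u$, so Bernoulli's inequality gives
\begin{equation}\label{eq:kq}
\lambda k_uq_u=\lambda k_u(1+\lambda)^{-k_u}\le1 .
\end{equation}
For $v\in N'(u)$, let $\cD_{uv}$ be the part of the sum $\cD_u$ with $w\in N'(v)\setminus u$. Plain edges lie on no cycle of length $3$ or $4$. The sets $N'(v)\setminus u$ are therefore pairwise disjoint and avoid $N[u]$, so
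\begin{equation}\label{eq:split}
\sum_{v\in N'(u)}\cD_{uv}\le\cD_u .
\end{equation}

\paragraph{The double star.}
Fix a plain edge $uv$ and let $T=N'(u)\cup N'(v)$. For the same reason, $T$ induces a tree with centers $u$ and $v$, and it avoids $N''(u)\cup N''(v)$. Condition on $S_0=S\setminus T$. Call $S_0$ \emph{open} if it avoids $N''(u)\cup N''(v)$. If it is not open, then $\xi_u\xi_v$, $h_uh_v$ and $h_u^2q_v$ all vanish.

Suppose that $S_0$ is open. Let $a$ be the number of vertices of $N'(u)\setminus v$ with no neighbor in $S_0$, and let $X$ be the part of $S$ among them. Define $b$ and $W$ in the same way for $N'(v)\setminus u$. Let $\pi_a,\pi_b$ be the product measures of Lemma~\ref{lem:cube} on these two sets of vertices. Put
\[
\alpha=(1+\lambda)^{-a},\qquad\beta=(1+\lambda)^{-b},\qquad z=1+\lambda\alpha+\lambda\beta,
\]
and let $\iota_X,\iota_W$ be the indicators of $X=\emptyset$ and $W=\emptyset$. The conditional law of $(X,W)$ is
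\begin{equation}\label{eq:law}
z^{-1}\pi_a(X)\pi_b(W)\,(1+\lambda\iota_X+\lambda\iota_W).
\end{equation}
The three terms correspond to $u,v\notin S$, to $u\in S$, and to $v\in S$.

Set $F_u(W)=\phi_u(S_0\cup W)$ and $F_v(X)=\phi_v(S_0\cup X)$. Since $Y_u=a+\iota_W$ and $Y_v=b+\iota_X$,
\begin{equation}\label{eq:qh}
q_u=\alpha(1+\lambda)^{-\iota_W},\quad q_v=\beta(1+\lambda)^{-\iota_X},\quad h_u=q_uF_u(W),\quad h_v=q_vF_v(X).
\end{equation}
The event $\xi_u\xi_v=1$ is the event $S=S_0$, and it has conditional probability $\alpha\beta/z$. On it we have $\phi_u=F_u(\emptyset)$, $\phi_v=F_v(\emptyset)$ and $k_v=b+1$.

The vertex $u$ is available exactly when $u,v\notin S$ and $X=\emptyset$. This happens together with a given $W$ with conditional probability $\alpha\pi_b(W)/z$. Hence
\begin{equation}\label{eq:Duv}
\cD_{uv}\ge\E\big[\mathbf 1_{\rm open}\,(\alpha/z)\,\cE(F_u)\big].
\end{equation}
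Let $\delta_{uv}=F_u(\emptyset)-\pi_b(F_u)$ and $\delta_{vu}=F_v(\emptyset)-\pi_a(F_v)$, and set both to zero if $S_0$ is not open. Lemma~\ref{lem:cube} and \eqref{eq:Duv} give
\begin{equation}\label{eq:hardy}
\E[\xi_u\xi_v\delta_{uv}^2]\le\cD_{uv},\qquad\lambda\,\E[\xi_u\xi_vk_v\delta_{uv}^2]\le2\cD_{uv}.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:average}]
Checking the four cases shows that
\begin{equation}\label{eq:four}
\frac{1+\lambda\iota_X+\lambda\iota_W}{(1+\lambda)^{\iota_X+\iota_W}}=1-\frac{\lambda^2}{(1+\lambda)^2}\,\iota_X\iota_W .
\end{equation}
By \eqref{eq:law} and \eqref{eq:qh}, for open $S_0$,
\[
\E[h_uh_v\mid S_0]=\frac{\alpha\beta}{z}\Big\{\pi_b(F_u)\pi_a(F_v)-\frac{\lambda^2\alpha\beta}{(1+\lambda)^2}F_u(\emptyset)F_v(\emptyset)\Big\}.
\]
Taking expectations gives
\[
\E[h_uh_v]=\E\big[\xi_u\xi_v\{(\phi_u-\delta_{uv})(\phi_v-\delta_{vu})-\lambda^2q_uq_v\phi_u\phi_v\}\big],
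\]
and therefore
\[
\E[\phi_u\phi_v]-\E[h_uh_v]=\E\big[\xi_u\xi_v\{(\phi_u\delta_{vu}+\phi_v\delta_{uv})-\delta_{uv}\delta_{vu}+\lambda^2q_uq_v\phi_u\phi_v\}\big].
\]
Multiply by $\lambda$ and sum over ordered plain pairs $(u,v)$. We bound the three terms in turn.

By Cauchy--Schwarz, \eqref{eq:hardy} and \eqref{eq:split}, the first is at most
\[
2\lambda\sum_v\E\Big|\phi_v\sum_{u\in N'(v)}\xi_u\delta_{uv}\Big|
\le\frac18\cN+8\lambda^2\sum_v\sum_{u\in N'(v)}\E[\xi_u\xi_vk_v\delta_{uv}^2]\le\frac18\cN+16\lambda\cD
\]
in absolute value. The second is at most $\lambda\sum_{(u,v)}\E[\xi_u\xi_v\delta_{uv}^2]\le\lambda\cD$. By \eqref{eq:kq}, the third is at most $\lambda^3\sum_u\E[k_uq_u^2\phi_u^2]\le\lambda^2\cN$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cancel}]
Condition on $S$ outside the star $\{u\}\cup N'(u)$. This determines $q_u$ and $\phi_u(S\setminus N[u])$. If $q_u>0$, the admissible states of the star have total weight $(1+\lambda)^{Y_u}+\lambda$. So in all cases
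\begin{equation}\label{eq:star}
\E[\xi_u\mid S\text{ outside the star}]=\frac{q_u}{1+\lambda q_u}.
\end{equation}
Thus $\E[h_u^2/q_u]=\E[(1+\lambda q_u)\phi_u^2]\le(1+\lambda)\E\phi_u^2$, which gives the first bound.

For the second bound, return to the double star. By \eqref{eq:law}, \eqref{eq:qh} and \eqref{eq:four},
\[
\E[h_u^2q_v\mid S_0]\le\frac{\alpha^2\beta}{z}\,\pi_b(F_u^2).
\]
Lemma~\ref{lem:cube} gives
\[
\beta\pi_b(F_u^2)\le\beta\{\Var_{\pi_b}(F_u)+2F_u(\emptyset)^2+2\delta_{uv}^2\}\le2\beta F_u(\emptyset)^2+3\cE(F_u).
\]
We have $\alpha\le1$, and $\alpha=(1+\lambda)q_u$ on the event $\xi_u\xi_v=1$. So \eqref{eq:Duv} yields
\[
\E[h_u^2q_v]\le2(1+\lambda)\,\E[\xi_vq_u\phi_u^2]+3\cD_{uv}.
\]
Multiply by $\lambda$, sum over $v\in N'(u)$ and over $u$, and apply \eqref{eq:kq} and \eqref{eq:split}.
\end{proof}

\section{Proof of Proposition~\ref{prop:positive}: Uniform positivity}\label{app:positive}
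We write $\mathbf P$ and $\mathbf E$ for the randomness of the graph, and $K$ for constants that depend only on $d$. The regular model is the pairing model on $M=dn$ points conditioned to be simple. For fixed $d$, this event has probability bounded away from zero \citep{wormald}.

\begin{lemma}[Deviations of the centered matrix]\label{lem:dev}
In both models, for fixed numbers $(y_{uv})_{u<v}$ in $[-\frac12,\frac12]$ and $s\ge0$,
\[
\mathbf P\Big(\sum_{u<v}(A_{uv}-p)y_{uv}\ge2p\sum_{u<v}y_{uv}^2+s\Big)\le K\sqrt n\,e^{-s}.
\]
\end{lemma}

\begin{proof}
Since $(e^{2y}-1)/2\le y+2y^2$ for $|y|\le\frac12$, it suffices by Markov's inequality to show that
\begin{equation}\label{eq:mgf}
\mathbf E\exp\Big(\sum_{u<v}A_{uv}y_{uv}\Big)\le K\sqrt n\,\exp\Big(\frac p2\sum_{u<v}(e^{2y_{uv}}-1)\Big).
\end{equation}
For $G(n,p)$, this follows from independence and $e^y-1\le(e^{2y}-1)/2$.

In the pairing model, let $\Gamma$ be the symmetric $M\times M$ matrix with $\Gamma_{ij}=e^{y_{uv}}$ when the points $i,j$ belong to distinct vertices $u,v$, and $\Gamma_{ij}=1$ otherwise. The expectation equals $\mathrm{haf}(\Gamma)/(M-1)!!$, where the hafnian is the total weight of all perfect matchings. We have $\mathrm{haf}(\Gamma)^2\le\mathrm{per}(\Gamma)$, as in \citet{af}. Indeed, superpose two matchings and orient each cycle so that its least point leaves along the first matching. This gives a weight-preserving injection into permutations.

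The inequality of \citet{cll} states that $\mathrm{per}(\Gamma)\le M!\prod_i(M^{-1}\sum_j\Gamma_{ij}^2)^{1/2}$. Also $M!\le M\{(M-1)!!\}^2$. The expectation is therefore at most
\[
\sqrt M\exp\Big(\frac1{4M}\sum_{i,j}(\Gamma_{ij}^2-1)\Big)=\sqrt M\exp\Big(\frac p2\sum_{u<v}(e^{2y_{uv}}-1)\Big).
\]
Conditioning on simplicity costs a factor $K$.
\end{proof}

For $T_1,T_2\subset V$, write $e(T_1,T_2)=\mathbf 1_{T_1}^\top A\mathbf 1_{T_2}$.

\begin{lemma}[Edge counts]\label{lem:count}
With high probability, each vertex meets at most two short edges, and all $T_1,T_2\subset V$ satisfy
\begin{equation}\label{eq:disc}
\big|e(T_1,T_2)-p|T_1||T_2|\big|\le\tfrac18p|T_1||T_2|+C_1\ell\,(|T_1|+|T_2|),\qquad C_1=161 .
\end{equation}
\end{lemma}

\begin{proof}
In both models, any $k\le dn/4$ given edges are all present with probability at most $K(2p)^k$. Two distinct cycles of length at most $4$ that share a vertex form a subgraph of bounded size with more edges than vertices. The expected number of such subgraphs is $O(1/n)$, which proves the first claim.

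The expected number of sets with $w\le n/d^3$ vertices that span at least $2w$ edges is at most
\[
K\sum_w\binom nw\binom{\binom w2}{2w}(2p)^{2w}\le K\sum_{1\le w\le n/d^3}\Big(\frac{e^3d^2w}{4n}\Big)^w=o(1).
\]
Let $m=|T_1|+|T_2|$. If $m\le n/d^3$, it follows that $e(T_1,T_2)\le4m$. Since also $p|T_1||T_2|\le m$, we get \eqref{eq:disc}.

If $m>n/d^3$, apply Lemma~\ref{lem:dev} with $s=5\ell m$ and
\[
y_{uv}=\pm\tfrac1{32}\big(\mathbf 1\{u\in T_1,v\in T_2\}+\mathbf 1\{v\in T_1,u\in T_2\}\big).
\]
This bounds $|e(T_1,T_2)-p|T_1||T_2|+p|T_1\cap T_2||$ by $\frac18p|T_1||T_2|+160\ell m$, which implies \eqref{eq:disc}. There are $\binom{2n}m\le d^{4m}$ pairs for each $m$, so the total failure probability is $o(1)$.
\end{proof}

The next lemma uses the division into light and heavy pairs of \citet{fks}. A \emph{label} is a pair $(\tilde h,\tilde q)$ such that $\tilde h\in d^{-1}\mathbb Z$, $0<|\tilde h|\le\sqrt d$, and $\tilde q\in[d^{-3}/2,1]$ is a power of $2$. There are at most $d^2$ labels. A \emph{labeled set} is a set $U\subset V$ with a label at each of its vertices. We order $U$ by decreasing $\tilde w_u=\tilde h_u^2/\tilde q_u$, breaking ties by vertex index, and write $\prec$ for this order. With $\eta=1/480$, define
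\[
y_{uv}=-\eta\,\frac{\tilde q_v\tilde h_u}{\tilde h_v}\quad(u\prec v),\qquad
\zeta_v=\sum_{u\prec v}\big\{(A_{uv}-p)y_{uv}-2(A_{uv}+p)y_{uv}^2\big\}.
\]

\begin{lemma}[Self-normalized bound]\label{lem:self}
With high probability, every labeled set $U$ satisfies $\sum_{v\in U}\zeta_v\le4\ell|U|+2n/d$.
\end{lemma}

\begin{proof}
A pair with $|y_{uv}|>\frac12$ makes a nonpositive contribution, since then $|y_{uv}|\le2y_{uv}^2$. Apply Lemma~\ref{lem:dev} to the other pairs. A given labeled set of size $t$ fails with probability at most $K\sqrt n\,d^{-4t}e^{-2n/d}$. Since $\binom nt\le d^t(1+1/d)^n$, there are at most $d^{3t}e^{n/d}$ such sets. The union bound is $o(1)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:positive}]
Assume the conclusions of Lemmas~\ref{lem:count} and~\ref{lem:self}. Fix $q$ and $h\ne0$ as in \eqref{eq:pencil}, and put
\[
w_u=\frac{h_u^2}{q_u},\qquad R=\sum_uh_u^2(Aq)_u,\qquad Q=p\sum_vq_v .
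\]
Scale $h$ so that $\sum_uw_u=n$. Then $\|h\|^2\le n$, and we must show that $-h^\top Ah\le C\ell n+R/20$.

\emph{Step 1: exceptional vertices.} Let $s_0=\lceil16C_1\ell/p\rceil$, so that $ps_0\le17C_1\ell$. Let $B$ be the union of
\[
B_1=\{u:w_u>d\},\qquad B_2=\{u:\deg u>2d\},\qquad B_3=\{u:Q>2(Aq)_u+ps_0\}.
\]
Clearly $|B_1|\le n/d$. Applying \eqref{eq:disc} to $(V,B_2)$ gives $|B_2|\le3C_1\ell n/d$.

To bound $B_3$, take any set $T$ of size $s_0$. By \eqref{eq:disc}, $e(T,T')\ge\frac34ps_0^2$ whenever $|T'|=s_0$. Hence fewer than $s_0$ vertices have fewer than $\frac34ps_0$ neighbors in $T$. As $q\le1$,
\[
\sum_{u\in T}(Aq)_u=\sum_vq_v\,e(\{v\},T)\ge\tfrac34ps_0\Big(\sum_vq_v-s_0\Big)=\tfrac34s_0(Q-ps_0).
\]
So some vertex of $T$ lies outside $B_3$, and therefore $|B_3|<s_0$. Altogether $p|B|\le21C_1\ell$.

\emph{Step 2: edges that meet $B$.} Let $E_B$ be the set of these edges. By \eqref{eq:disc}, any set $T$ contains at most $e(B\cap T,T)\le26C_1\ell|T|$ of them. By repeatedly removing a vertex of minimum degree, we can orient $E_B$ with all out-degrees at most $52C_1\ell$. (Orientations are used in a similar way by \citealt{hayes}.) For an edge $v\to u$ we have $2|h_uh_v|\le40w_v+q_vh_u^2/40$. Summing gives
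\begin{equation}\label{eq:EB}
2\sum_{uv\in E_B}|h_uh_v|\le C\ell n+R/40 .
\end{equation}

\emph{Step 3: rounding.} Let $h'$ be $h$ with its coordinates in $B$ set to zero. Round $h'$ toward zero to a vector $\tilde h$ with entries in $d^{-1}\mathbb Z$. The graph $G-B$ has maximum degree at most $2d$, so
\begin{equation}\label{eq:round}
|h'^\top Ah'-\tilde h^\top A\tilde h|\le2d\cdot\frac{\sqrt n}{d}\cdot2\sqrt n=4n .
\end{equation}
Let $U$ be the support of $\tilde h$. For $u\in U$ we have $d^{-1}\le|h_u|\le\sqrt d$ and $q_u\ge h_u^2/d\ge d^{-3}$. Round $q_u$ down to a power of $2$, denoted $\tilde q_u$. Then $U$ is a labeled set with $\tilde w_u\le2w_u\le2d$.

\emph{Step 4: centering.} List $U$ in order as $v_1,v_2,\ldots,v_{|U|}$, and set $\tilde w_{v_{|U|+1}}=0$. Each initial segment is itself a labeled set with the same values $\zeta_v$. By Lemma~\ref{lem:self} and summation by parts,
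\[
\sum_{v\in U}\tilde w_v\zeta_v\le\sum_t(\tilde w_{v_t}-\tilde w_{v_{t+1}})\Big(4\ell t+\frac{2n}d\Big)
=4\ell\sum_{v\in U}\tilde w_v+\frac{2n}d\,\tilde w_{v_1}\le12\ell n .
\]
Now $\tilde w_vy_{uv}=-\eta\tilde h_u\tilde h_v$ and $\tilde w_vy_{uv}^2=\eta^2\tilde q_v\tilde h_u^2$. Dividing by $\eta$ gives
\[
-\sum_{u\prec v}(A_{uv}-p)\tilde h_u\tilde h_v\le\frac{12\ell n}\eta+2\eta\sum_{u\prec v}(A_{uv}+p)\tilde q_v\tilde h_u^2
\le\frac{12\ell n}\eta+2\eta R+2\eta Q\sum_{u\notin B}h_u^2 .
\]
By the definition of $B_3$, we have $Q\sum_{u\notin B}h_u^2\le2R+17C_1\ell n$. Twice the left side equals
\[
-\tilde h^\top A\tilde h+p\Big(\sum_u\tilde h_u\Big)^2-p\|\tilde h\|^2\ \ge\ -\tilde h^\top A\tilde h-d .
\]
For $n\ge d$ we conclude that $-\tilde h^\top A\tilde h\le C\ell n+12\eta R=C\ell n+R/40$. Together with \eqref{eq:EB} and \eqref{eq:round}, this completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:slow} and Proposition~\ref{prop:sharp}: Slow mixing}\label{app:slow}
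We use two known facts. The first is the bottleneck bound \citep[Chapter 7]{lp}. If $\mu(\mathcal A)\le\frac12$ and every transition that leaves $\mathcal A$ starts or ends in a set $\partial$, then $\tmix\ge\mu(\mathcal A)/\{8\mu(\partial)\}$. The second is that a random graph of degree $d$ has chromatic number at most $(1+o_d(1))d/(2\ell)$ with high probability \citep{luczak,fl}.

\begin{proof}[Proof of Theorem~\ref{thm:slow}]
We may assume $\varepsilon<1$. Let $\theta_1=(1+\varepsilon)/(2+\varepsilon)$, fix $\theta\in(\frac12,\theta_1)$, and put $\tau=(\theta_1-\theta)^2$. Choose $\sigma\in(0,1)$ so small that $\sigma<\tau\{\theta(2-\sigma)-1\}$. With $m=n\ell/d$, set
\[
k=\lceil(2-\sigma)m\rceil,\qquad j=\lceil\theta k\rceil,\qquad t=\lceil\tau m\rceil .
\]

Let $J\subset I$ and let $T$ be disjoint from $I$. The probability that $I$ is independent and $e(J,T)=0$ is at most
\[
K\exp\Big\{-p\binom{|I|}2-p|J||T|\Big\}.
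\]
This is clear for $G(n,p)$. In the pairing model, expose the partners of the points of $I$ one at a time, starting with those of $J$. At step $i$, the remaining $d|I|-i$ points of $I$ are forbidden. If $i\le d|J|$, so are the $d|T|$ points of $T$. Fewer than $dn$ points are left at each step, and the bound follows.

Taking $T=\emptyset$ and a union bound shows that, with high probability, every independent set has size at most $2m$. Next, for large $d$ the number of triples $(I,J,T)$ with sizes $(k,j,t)$ is at most $\binom nk2^k\binom nt\le e^{(k+t)\ell}$. The expected number of them with $I$ independent and $e(J,T)=0$ is thus at most
\[
K\exp\Big[m\ell\Big\{\frac{\sigma(2-\sigma)}2-\tau\big(\theta(2-\sigma)-1\big)+o(1)\Big\}\Big]=o(1).
\]
So with high probability there is no such triple.

In an optimal coloring, the largest class has at most $2m$ vertices, so the second largest has at least $k$. This gives disjoint independent sets $I_1,I_2$ of size $k$. Since $2j>2m$, the events $\{|S\cap I_i|\ge j\}$ are disjoint. One of them, say $\mathcal A=\{|S\cap I|\ge j\}$, has $\mu(\mathcal A)\le\frac12$. Let $\partial=\{|S\cap I|=j\}$.

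Once $J=S\cap I$ of size $j$ is fixed, fewer than $t$ vertices outside $I$ can be occupied. Hence $Z\mu(\partial)\le\binom kj\lambda^j(1+\lambda)^t$. Counting only subsets of $I$ gives $Z\mu(\mathcal A)\ge\frac12(1+\lambda)^k$ for large $n$, because $\lambda/(1+\lambda)\ge\theta_1>\theta$.

For large $n$ we also have $j/(k-t)\le\theta_1$, so $\lambda^j(1+\lambda)^{t-k}$ is decreasing on $\lambda\ge1+\varepsilon$. By Hoeffding's inequality,
\[
\frac{\mu(\partial)}{\mu(\mathcal A)}\le2\cdot3^t\,\mathbb P\{\mathrm{Bin}(k,\theta_1)=j\}\le\exp\{-(2-\log3)\tau m+O(1)\},
\]
uniformly in $\lambda\ge1+\varepsilon$. The bottleneck bound finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Split $V$ into two halves and expose the edges inside each half. By the bound on the chromatic number, with high probability the halves contain independent sets $I_1,I_2$ of size $m=\lceil n\ell/d\rceil$. The edges between $I_1$ and $I_2$ are still independent, and $\lambda pm\ge C$. Consider the hard-core model on $G[I_1\cup I_2]$, and let $\partial=\{|S\cap I_1|=|S\cap I_2|\}$. Writing $j=\lambda my$, the expected weight of $\partial$ is
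\[
\sum_j\binom mj^2\lambda^{2j}(1-p)^{j^2}\le(m+1)\exp\Big[\lambda m\sup_{y>0}\{2y\log(e/y)-Cy^2\}\Big]\le(m+1)e^{\lambda m/4}
\]
for large $C$. So with high probability this weight is at most $e^{\lambda m/3}$. Each of the sets $\{|S\cap I_1|>|S\cap I_2|\}$ and $\{|S\cap I_1|<|S\cap I_2|\}$ has weight at least $(1+\lambda)^m-1\ge e^{\lambda m/2}$ for large $n$, and can be left only through $\partial$. Apply the bottleneck bound to the lighter of the two.
\end{proof}

\section{Proof of Corollary~\ref{cor}: Density, counting and optimal mixing}\label{app:cor}
\begin{proof}
Let $a_v=\E\xi_v$, so that $\mu(v\in S)=\lambda a_v$. Applying $\gamma\ge\frac12$ to linear functions gives
\begin{equation}\label{eq:lin}
\Var\Big(\sum_{v\in S}x_v\Big)\le2\sum_v\mu(v\in S)\,x_v^2
\end{equation}
on every induced subgraph. In particular, $\Var|S|\le2\E|S|$.

(i) Let $\rho=\E|S|/n=\lambda\sum_va_v/n$. Let $V_0$ be the set of vertices that meet no short edge and have no neighbor of degree above $d+d^{2/3}$. By local convergence and the Poisson tail bound, $|V_0|\ge(1-1/d)n$ with high probability. For $u\in V_0$, \eqref{eq:star} and Jensen's inequality give $a_u\ge e^{-\lambda\E Y_u}/(1+\lambda)$.

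Let $v$ be a neighbor of $u$. A state that avoids $N(v)\setminus u$ has the form $S'$, $S'\cup u$ or $S'\cup v$, with $v$ available in $S'$. Therefore $\E Y_u\le(1+2\lambda)\sum_{v\in N(u)}a_v$. Averaging over $V_0$ and using Jensen's inequality again,
\[
\rho\ge\frac\lambda2\exp\{-(1+O(1/\ell))\,d\rho\}.
\]
If $d\rho\le\ell$, this forces $d\rho\ge\ell-2\log\ell-C$. Otherwise there is nothing to prove.

(ii) Delete the vertices $v_1,\ldots,v_n$ one at a time, and let $G_i$ be the graph just before $v_i$ is deleted. Then $1/Z=\prod_i\mu_{G_i}(v_i\notin S)$. Each factor is at least $1/2$ and can be estimated by sampling, using Theorem~\ref{thm:fast}. This is the standard reduction of \citet{jvv}.

(iii) Conditioning on the states of some vertices leaves a hard-core model on an induced subgraph. By \eqref{eq:lin}, its covariance matrix is at most $2(1+\lambda)$ times its diagonal. Thus $\mu$ is spectrally independent with constant $2(1+\lambda)$. Its nonzero conditional marginals are at least $\lambda(1+\lambda)^{-d-1}$. \citet{clv} proved that for the hard-core model on graphs of bounded degree, these two properties imply $\tmix=O(n\log n)$, with a constant that depends only on the degree and the two bounds.
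\end{proof}

\end{document}
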